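# The ghost effect and the steady hydrodynamic limit of the Boltzmann equation for large data

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every nondegenerate smooth solution of the steady ghost-effect equations, of any size and in any smooth bounded domain, is the small Knudsen number limit of nonnegative solutions of the steady hard-sphere Boltzmann equation with diffuse reflection. Three unconditional results follow: Fourier's law for an arbitrary ratio of wall temperatures, the ghost-effect limit in long channels with an arbitrary temperature ratio along the wall, and the steady Navier–Stokes limit at all Reynolds numbers outside a discrete set.

## 1. Results

Let $\Omega$ be a bounded connected domain with smooth nonempty boundary, in $\mathbb R^3$ or in a quotient of $\mathbb R^3$ by translations. It need not be convex. Let $n$ be the outer normal and $\gamma_\pm=\{x\in\partial\Omega,\ \pm v\cdot n>0\}$. A subscript $\tau$ denotes a tangential part.

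The wall has a smooth temperature $T_w>0$ and a smooth tangential velocity $\varepsilon u_w$. With $Q$ the symmetric bilinear hard-sphere operator, we study
$$\varepsilon v\cdot\nabla F=Q(F,F),\qquad \mathcal BF:=F|_{\gamma_-}-M_w\,j(F)=0,\tag{1.1}$$
where $j(F)=\int_{v\cdot n>0}F\,v\cdot n\,dv$ and $M_w=(2\pi T_w^2)^{-1}e^{-|v-\varepsilon u_w|^2/2T_w}$.

Normalize the pressure to $1$. Formally [KGF, So], $F$ tends to
$$\mu_T=(2\pi)^{-3/2}T^{-5/2}e^{-|v|^2/2T}$$
and has momentum $\varepsilon m$, where $U=(T,m,p)$ solves the *ghost-effect system*
$$\operatorname{div}m=0,\qquad \operatorname{div}\big(\tfrac52Tm-\kappa\nabla T\big)=0,\qquad \nabla p+\operatorname{div}\Sigma=0,\tag{1.2}$$
$$\Sigma=\big(Tm\otimes m-2\lambda\operatorname{sym}\nabla(Tm)+k_1\nabla^2T+k_2\nabla T\otimes\nabla T\big)^\circ,$$
$$T=T_w,\qquad Tm=u_w+\beta\nabla_\tau T_w\quad\text{on }\partial\Omega.\tag{1.3}$$
Here ${}^\circ$ is the trace-free part. The coefficients are the classical functions of $T$, recalled in §§3–4. Both $\kappa$ and $\lambda$ are positive multiples of $\sqrt T$.

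A solution is **nondegenerate** if every smooth solution $(\theta,m',p')$ of the linearization of (1.2) with $\theta=m'=0$ on $\partial\Omega$ has $\theta=m'=0$. If the data and the solution are invariant under a compact group $\mathbb G$ of isometries, we require this only for $\mathbb G$-invariant $(\theta,m',p')$.

### Previous results

- Esposito, Guo, Marra and Wu [EGMW1, EGMW2] justified (1.2) when $u_w=0$ and $\|\nabla T_w\|_{W^{3,\infty}}$ is small.
- Esposito, Guo, Kim and Marra [EGKM] proved the steady incompressible Navier–Stokes–Fourier limit for small data. Small Couette flows are treated in [DLSY].
- Even between parallel plates, the hydrodynamic limit was known only for a small temperature difference [ELM, DLYZ]. The large-data slab solutions of [AN1] are weak solutions at fixed $\varepsilon$.
- The first Taylor–Couette and Rayleigh–Bénard bifurcations are treated in their special geometries in [AN2, AEMN].
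- The recent constructions of non-isothermal steady states in [Me, CZ] assume small temperature variations.

### New results

**Theorem 1.** *Let $U_0=(T_0,m_0,p_0)$, $T_0>0$, be any smooth nondegenerate solution of (1.2)–(1.3). For all small $\varepsilon$, problem (1.1) has a solution $F_\varepsilon\ge0$ with $\iint|v|^2F_\varepsilon=3|\Omega|$ and*
$$|F_\varepsilon-\mu_{T_0}|\le C\varepsilon^{2/3}e^{-c_0|v|^2},$$
$$\Big\|\frac1\varepsilon\int vF_\varepsilon\,dv-m_0\Big\|_{L^2}+\Big\|\frac1\varepsilon\int\frac{|v|^2}2vF_\varepsilon\,dv-\tfrac52T_0m_0+\kappa(T_0)\nabla T_0\Big\|_{L^2}\le C\varepsilon^{1/2}.$$
*The constants $C,c_0>0$ are independent of $\varepsilon$. The solution is locally unique in the sense of §6.*

The following corollaries have no nondegeneracy hypothesis.

**Corollary 2 (Fourier's law).** *Let $\Omega$ lie between parallel plates, coaxial cylinders or concentric spheres, at rest and held at any two positive temperatures. Then the conclusions of Theorem 1 hold with $m_0=0$ and $\operatorname{div}(\kappa(T_0)\nabla T_0)=0$.*

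**Corollary 3 (large tangential variation).** *Let $\vartheta$ be any smooth positive $1$-periodic function. Take $\Omega=(\mathbb R/N\mathbb Z)\times(\mathbb R/\mathbb Z)\times(0,1)$, $T_w=\vartheta(x_1/N)$ and $u_w=0$. For every $N\ge N_0(\vartheta)$, system (1.2)–(1.3) has a solution for which the conclusions of Theorem 1 hold.*

**Corollary 4 (large Reynolds numbers).** *Fix any $\Omega$ and any smooth tangential field $V$. Take $T_w=1$ and $u_w=sV$. For every $s\in\mathbb R$ outside a closed discrete set, the problem*
$$u\cdot\nabla u+\nabla P=\lambda(1)\Delta u,\qquad \operatorname{div}u=0,\qquad u|_{\partial\Omega}=sV$$
*has a solution for which the conclusions of Theorem 1 hold with $T_0=1$, $m_0=u$.*

We assume smooth data, whereas [EGMW1] assumes finite regularity. We do not prove that (1.2) is solvable for all data, and we do not study dynamical stability.

### Method

The dual Stokes problem, the dual Knudsen layer and the use of Hardy's inequality come from [EGMW1]. The passage from $L^2$ and $L^6$ to $L^\infty$ follows [Gu, EGKM]. Three further ingredients remove smallness.

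1. A truncated local Maxwellian weight serves for both $L^2$ and $L^\infty$ at every temperature ratio.
2. A Gårding-type inequality, uniform in $\varepsilon$, leaves only compact fluid terms on its right side. Nondegeneracy removes them.
3. We regularize the Knudsen layer without spoiling its equation, and cancel the next error by duality. This makes the nonlinearity subcritical.

**Conventions.** Throughout, $\varepsilon$ is small and constants are independent of it. The symbol $O(\varepsilon^{s-})$ means $O(\varepsilon^{s-a})$ for every $a>0$. The *moments* of $f$ are $\int(1,v,|v|^2)f\,dv$. Unknowns and data are $\mathbb G$-invariant, but test functions need not be.

We use standard $H^k$ regularity for the Dirichlet problems of the Laplace, Lamé and variable-viscosity Stokes operators [ADN]. Up to compact terms, the linearization of (1.2) is triangular: a Laplace equation for $\theta\in H^{k+3}$, followed by a Stokes system for $m'\in H^{k+2}$. It therefore has index zero, and nondegeneracy gives:

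**(N)** The linearized system is uniquely solvable, up to a constant in $p'$, for all smooth boundary values with $\int_{\partial\Omega}m'\cdot n=0$, with estimates in every $H^k$.

## 2. A truncated Maxwellian weight

In §4 we choose an $\varepsilon$-dependent $U=(T,m,p)$, with $p$ bounded, such that
$$(T,m,\nabla p)=(T_0,m_0,\nabla p_0)+O(\varepsilon^{1-})\ \text{in every }C^k,\qquad T|_{\partial\Omega}=T_w+O(\varepsilon).\tag{2.1}$$
Put $\mu=\mu_T$ and $e=\partial_T\mu=\mu(|v|^2-5T)/2T^2$. Let $L=-2Q(\mu,\cdot)=\nu-K$, where $\nu\simeq\langle v\rangle$. Decompose
$$f=\mathfrak p\mu+\mu\,b\cdot v+ce+f^\perp,$$
where $f^\perp$ has zero moments. Thus $b=\int vf$ and $\mathfrak p=\frac13\int|v|^2f$.

Set $T_*=2\max T_0$, $R=\varepsilon^{-1/4}$, and
$$\varpi=\exp\Big(-\tfrac14\big(\tfrac1T-\tfrac1{T_*}\big)(|v|^2-R^2)_+\Big),\qquad W=\mu^{-1/2}\varpi,\qquad w=\langle v\rangle^3W.$$
Then $W\gtrsim W_*:=e^{|v|^2/4T_*}$. The function $v\cdot\nabla\log W$ is odd in $v$, and
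$$|v\cdot\nabla\log W|\lesssim\langle v\rangle\min(\langle v\rangle^2,\varepsilon^{-1/2}).\tag{2.2}$$

We use the norms
$$|f|_\pm=\|\langle v\rangle^{\pm1/2}Wf\|_{L^2_v},\qquad \|f\|=\big\||f|_+\big\|_{L^2_x},\qquad \|f\|_-=\big\||f|_-\big\|_{L^2_x},$$
$$\|f\|_\infty=\operatorname{ess\,sup}w|f|,\qquad |f|_\gamma^2=\int W^2f^2|v\cdot n|,\qquad \|\phi\|_*=\|\langle v\rangle^{1/2}\phi/W\|_{L^2_{x,v}}.$$
The boundary integral is over the part of $\gamma=\gamma_+\cup\gamma_-$ where $f$ is defined. For functions of $x$ alone, $\|\cdot\|$ is the $L^2$ norm.

**Lemma 5.**

(a) $|Q(f,g)|_-\lesssim|f|_+|g|_+$ and $\|Q(f,g)/\langle v\rangle\|_\infty\lesssim\|f\|_\infty\|g\|_\infty$.

(b) The kernel $\mathsf k(x,v,v')$ of $wKw^{-1}$ satisfies $\int|\mathsf k|\,dv'\lesssim\langle v\rangle^{-1}$.

(c) If $S$ has zero moments, then $|\int W^2fS\,dv|\lesssim|S|_-(|f^\perp|_++\varepsilon|f|_+)$.

(d) $\int W^2fLf\,dv\ge c_0|f^\perp|_+^2-C\varepsilon^2|f|_+^2$.

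Parts (a) and (b) hold for gain and loss terms separately.

*Proof.* (a) Up to a bounded additive term, $\log W$ is a concave function of $|v|^2$ that vanishes at $0$ and has slope at least $1/4T_*$. Hence in a collision
$$W(v)W_*(v_*)\lesssim W(v')W(v_*').$$
Together with $\langle v\rangle\le\langle v'\rangle\langle v_*'\rangle$, this gives the $L^\infty$ bound for the gain term. The $L^2$ bound follows from Cauchy–Schwarz and the pre/post-collisional change of variables. The loss term is immediate. The same proof works with $W_*$ in place of $W$.

(b) Grad's estimates (see [Gu, Lemma 3]) bound the kernel of $\hat K=\mu^{-1/2}K\mu^{1/2}$ by a multiple of
$$\mathsf g_T=\big(|v-v'|+|v-v'|^{-1}\big)e^{-(|v-v'|^2+s^2)/8T},\qquad s=\frac{|v|^2-|v'|^2}{|v-v'|},$$
and give $\int\langle v-v'\rangle^3\mathsf g_T\,dv'\lesssim\langle v\rangle^{-1}$. Since $2\big||v|^2-|v'|^2\big|\le|v-v'|^2+s^2$, we have $\mathsf g_T\,\varpi(v)/\varpi(v')\le\mathsf g_{T_*}$. This proves (b).

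(c) The function $(f-f^\perp)/\mu$ is a collision invariant, so its contribution is $\int(\varpi^2-1)S(f-f^\perp)/\mu$. The integrand vanishes for $|v|\le R$, so the integral is $O(e^{-c_0R^2})|S|_-|f|_+$.

(d) The kernel of $\varpi\hat K\varpi^{-1}-\hat K$ is $O(\mathsf g_{T_*})$ and vanishes when $|v|,|v'|\le R$. By Schur's test its $L^2$ operator norm is $O(R^{-1/2})$. As in (c), the projection of $Wf^\perp$ on $\ker(\nu-\hat K)$ is $o(1)|f^\perp|_+$. The usual spectral gap therefore gives $\int W^2f^\perp Lf^\perp\gtrsim|f^\perp|_+^2$. The cross term is the one estimated in (c), with $S=Lf^\perp$. ∎

## 3. Knudsen layers

Let $M(\xi)$ be the standard Gaussian and $L_1=-2Q(M,\cdot)$. Let $\mathcal S$ be the class of smooth functions all of whose derivatives are $O(M^{1-a})$ for every $a>0$. We use these standard consequences of Grad's kernel formula (cf. [Ca, Gu]):

- $K$ and $\nabla_\xi K$ preserve the property of being $O(M^{1-a})$ for all $a>0$.
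- $Q$ preserves $\mathcal S$, and so does $L_1^{-1}$ on functions with zero moments.

Write $\varphi\prec\rho$ if for every $a>0$ we have $|\varphi(\eta,\xi)|\le C_a\rho\,e^{-c_a\eta}M^{1-a}$ with $c_a>0$.

**Milne theorem** ([BCN]; with these weights, [EGMW1, Theorem 3.1]). *For $\phi\in\mathcal S$ there are a unique $\phi_\infty\in\ker L_1$ with $\int\xi_1\phi_\infty=0$ and a unique $\varphi\prec1$ such that*
$$\xi_1\partial_\eta\varphi+L_1\varphi=0\quad(\eta>0),\qquad \varphi(0,\xi)=\phi-\phi_\infty\quad(\xi_1>0).\tag{3.1}$$

For any decaying solution of this equation, the fluxes $\int\xi_1(1,\xi,|\xi|^2)\varphi\,d\xi$ are constant in $\eta$, hence zero.

Fix $\varrho\in C_c^\infty(0,1)$ with integral $1$, and put $\varphi^\delta=\int\varrho(s)\varphi(\eta+\delta s,\xi)\,ds$. This is again an exact solution of the half-space equation.

**Lemma 6.** *Uniformly for $0<\delta<1/2$, and for all $k,a>0$,*
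$$\varphi^\delta\prec1,\qquad \varphi^\delta-\varphi\prec\min(1,\delta/|\xi_1|),\qquad \nabla_{\eta,\xi}\varphi^\delta\prec\delta^{-1},\tag{3.2}$$
$$\iint\langle\eta\rangle^k\langle\xi\rangle^k|\nabla_{\eta,\xi}\varphi^\delta|^2M^{-1}\le C_{k,a}\delta^{-a}.\tag{3.3}$$

*Proof.* The equation gives $\xi_1\partial_\eta\varphi\prec1$, so $\varphi(\eta+t)-\varphi(\eta)\prec\min(1,t/|\xi_1|)$. This proves the first two bounds, and also
$$y:=\partial_\eta\varphi^\delta\prec\min(\delta^{-1},|\xi_1|^{-1}).$$
With $\sigma=\nu/|\xi_1|$ we have, for $\xi_1>0$,
$$\varphi(\eta)=e^{-\sigma\eta}\varphi(0)+\int_0^\eta\sigma e^{-\sigma t}(\nu^{-1}K\varphi)(\eta-t)\,dt.$$
For $\xi_1<0$ there is the corresponding integral over $(\eta,\infty)$. Since $|\nabla\sigma|\lesssim\sigma(1+|\xi_1|^{-1})$, differentiation gives
$$\nabla_\xi\varphi\prec1+|\xi_1|^{-1},\qquad\text{and}\qquad\nabla_\xi\varphi\prec1+\eta/\xi_1^2\quad\text{for }\xi_1>0.$$
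Thus $\xi_1\varphi$ is Lipschitz in $\xi$, with gradient $\prec1$. The identity
$$\nu\varphi^\delta=K\varphi^\delta+\delta^{-1}\int\varrho'(s)\,\xi_1\varphi(\eta+\delta s)\,ds$$
completes (3.2). We also obtain $\nabla_\xi\varphi^\delta(0)\prec\min(\delta^{-1},1+\delta/\xi_1^2)$ for $\xi_1>0$. Consequently
$$\int|\xi_1|\,y(0)^2M^{-1}\lesssim|\log\delta|,\qquad \int_{\xi_1>0}\xi_1|\nabla_\xi\varphi^\delta(0)|^2M^{-1}\lesssim1.\tag{3.4}$$

The function $y$ is a decaying solution, so its fluxes vanish. For $\phi\in\{\xi_2,\xi_3,|\xi|^2-5\}$ put $\hat\phi=M^{-1}L_1^{-1}(\xi_1\phi M)$. Then
$$\partial_\eta\int\xi_1\hat\phi\,y=-\int\xi_1\phi\,y=0,$$
so $\int\xi_1\hat\phi\,y=0$. As $\int\xi_1\hat\phi\,\phi M>0$, these three identities bound the coefficients of the three functions $\phi M$ in $y$ by $y^\perp$. The identities $\int\xi_1y=\int\xi_1^2y=0$ bound the other two coefficients.

The energy identity and (3.4) now give $\iint y^2/M\lesssim|\log\delta|$. Next, the energy identity for
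$$(\xi_1\partial_\eta+\nu)\nabla_\xi\varphi^\delta=-(y,0,0)+\nabla_\xi K\varphi^\delta-\varphi^\delta\nabla\nu$$
and (3.4) give $\iint|\nabla_\xi\varphi^\delta|^2/M\lesssim|\log\delta|$. By (3.2), the integral in (3.3) is $O(\delta^{-2})$ for arbitrarily large $k$. Hölder interpolation yields (3.3). ∎

### The two layers

Define $A=L^{-1}(ve)$ and $B=\mu^{-1}L^{-1}(\mu(v\otimes v)^\circ)$. They are radial multiples of $v$ and $(v\otimes v)^\circ$. The transport coefficients are
$$\kappa=\tfrac12\int|v|^2v_1A_1,\qquad\Lambda:=T\lambda=\int\mu v_1v_2B_{12}.$$

Let $d=\operatorname{dist}(x,\partial\Omega)$ and $\eta=d/(\varepsilon T)$. Fix a cutoff $\chi(d)$, equal to $1$ near the wall and supported in a thin collar, where we set $n=-\nabla d$. Locally write $v=\sqrt T\,O(x)\xi$, where $O$ is a smooth rotation with first column $-n$.

By hard-sphere scaling, the Milne theorem provides decaying vector-valued functions $G,H$ with
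$$-\tfrac{v\cdot n}T\partial_\eta G+LG=0,\qquad G|_{\eta=0}=A-(\alpha_0\mu+\alpha_1e)n-\tfrac\beta T\mu v_\tau\quad(v\cdot n<0),$$
$$\tfrac{v\cdot n}T\partial_\eta H+\mu^{-1}L(\mu H)=0,\qquad H|_{\eta=0}=-(Bn)_\tau-\alpha v_\tau\quad(v\cdot n>0).$$
For $H$, apply the theorem to $\mu H(-v)$. The form of the subtracted states follows from uniqueness and $O(2)$ symmetry about $n$. This defines smooth functions $\alpha_0,\alpha_1,\beta,\alpha$ of $T$.

The function $H$ is tangential and odd in $v_\tau$. So is
$$\Xi=\alpha v_\tau+(Bn)_\tau+H|_{\eta=0},$$
which vanishes for $v\cdot n>0$. Since $\mu H$ has zero momentum flux,
$$\int_{v\cdot n<0}\mu\,(V\cdot v)\,\Xi\,|v\cdot n|\,dv=-\Lambda V_\tau\qquad(V\in\mathbb R^3).\tag{3.5}$$

From now on **$\delta=\varepsilon^{5/4}$**, and $\Xi^\delta$ denotes $\Xi$ with $H^\delta$ in place of $H$.

For functions that are locally finite sums of products $a(x)\varphi(\eta,\xi)$, define $\mathsf D$ by
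$$\varepsilon v\cdot\nabla=-\tfrac{v\cdot n}T\partial_\eta+\varepsilon\mathsf D.$$
Then $\mathsf D(a\varphi)$ is $(v\cdot\nabla a)\varphi$ plus $a$ times a combination of $\xi_i\eta\partial_\eta\varphi$ and $\xi_i\xi_j\partial_{\xi_k}\varphi$ with smooth coefficients.

Put $\mathcal G=\chi\nabla T\cdot G^\delta$ and, for $\omega\in H^1$, $\mathcal H=\chi\,\omega\cdot H^\delta$. Lemma 6 gives
$$\|e^{c_0\eta}\mathcal G\|_\infty\lesssim1,\qquad\|\mathsf D\mathcal G\|_\infty\lesssim\delta^{-1},\qquad\|\langle\eta\rangle^2\mathsf D\mathcal G\|\lesssim\varepsilon^{\frac12-},\tag{3.6}$$
$$\|\langle\eta\rangle\mathcal H\|_*+\|\langle\eta\rangle\mathsf D\mathcal H\|_*\lesssim\|e^{-c_0\eta}\nabla\omega\|+\varepsilon^{\frac12-}\|\omega\|_{H^1}.\tag{3.7}$$
In (3.7) we use $\|\sup_d|\omega|\|_{L^2(\partial\Omega)}\lesssim\|\omega\|_{H^1}$. On $|v|\le R$, where $W=\mu^{-1/2}$, we apply (3.3). On $|v|>R$, (3.2) gives the negligible factor $\delta^{-1}e^{-c_0R^2}$.

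## 4. The approximate solution

### The norm on the data

Call $(\psi,q)$ *admissible* if $\psi\in H^2\cap H^1_0$, $\operatorname{div}\psi=0$, $q\in H^1$ and $\int_{\partial\Omega}q=0$. Put $\omega=(n\cdot\nabla)\psi$ in the collar. On $\partial\Omega$ we have $\nabla\psi=\omega\otimes n$ and $\omega\cdot n=0$. Let $\zeta\in H^1$ be a divergence-free extension of $\alpha\omega|_{\partial\Omega}$, given by a fixed bounded linear operator. Define
$$\Psi=(\psi+\varepsilon\zeta)\cdot v+\varepsilon q+\varepsilon(\nabla\psi:B+\mathcal H).$$
Then $\Psi|_\gamma=\varepsilon(q+\omega\cdot\Xi^\delta)$.

For a source $S$ and a boundary datum $h$ on $\gamma_-$, put
$$\ell(\psi,q)=\varepsilon^{-2}\iint S\Psi+\varepsilon^{-1}\int_{\gamma_-}h\Psi|v\cdot n|.$$
Let $\|\ell\|$ be its norm on admissible pairs in $H^2\times H^1$. Define
$$Y=\|S\|_-+\varepsilon^{1/2}|h|_\gamma+\varepsilon^{-1}\Big\|\int(1,v,|v|^2)S\,dv\Big\|_{H^{-1}}+\|\ell\|,$$
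$$\|(S,h)\|_{\mathcal Y}=Y+\varepsilon^{3/2}\big(\|S/\langle v\rangle\|_\infty+\|h\|_\infty\big).$$

### The expansion

For any smooth $U$ with $T>0$, set
$$F_1=\mu\,m\cdot v-A\cdot\nabla T,$$
$$F_2=p\mu+L^{-1}\big(Q(F_1,F_1)-v\cdot\nabla F_1\big)^\perp,\qquad F_3=L^{-1}\big(2Q(F_1,F_2)-v\cdot\nabla F_2\big)^\perp.$$
The function $F_j$ has parity $(-1)^j$ in $v$. The moments of $F_1$ are $(0,m,0)$, and
$$v\cdot\nabla\mu+LF_1=0,\qquad v\cdot\nabla F_1+LF_2-Q(F_1,F_1)\ \text{ is radial in }v.\tag{4.1}$$
The classical Hilbert computation ([So], [EGMW2, §2.1]) gives
$$\int\tfrac12|v|^2vF_1=\tfrac52Tm-\kappa\nabla T,\qquad\int v\otimes v\,F_2=pI+\Sigma.\tag{4.2}$$
The second identity defines $k_1$ and $k_2$. Put
$$F^I=\mu+\varepsilon F_1+\varepsilon^2F_2+\varepsilon^3F_3,\qquad F_a=F^I+\varepsilon\mathcal G,$$
$$S_a=Q(F_a,F_a)-\varepsilon v\cdot\nabla F_a,\qquad h_a=-\mathcal BF_a.$$

**Proposition 7.** *There is $U$ satisfying (2.1) such that $\iint|v|^2F_a=3|\Omega|$, $\|F_a-\mu\|_\infty\lesssim\varepsilon$ and $\|(S_a,h_a)\|_{\mathcal Y}\lesssim\varepsilon^{\frac94-}$.*

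*Proof.* Take $U=U_0+\varepsilon U_1$, where $U_1=(T_1,m_1,p_1)$ solves the linearized system and
$$T_1=\alpha_1(T_w)\,\partial_nT_0\quad\text{on }\partial\Omega.$$
The boundary value of $m_1$ is chosen below. It has zero total flux and is $O(\varepsilon^{0-})$ in every $C^k$. By (N), condition (2.1) holds, and hence $\|F_a-\mu\|_\infty\lesssim\varepsilon$. The layer contributes $O(\varepsilon^2)$ to $\iint|v|^2F_a$, so adding a bounded constant to $p$ gives the normalization.

Below, $(\psi,q)$ is admissible with norm at most $1$.

*Interior residual.* Let $S^I=Q(F^I,F^I)-\varepsilon v\cdot\nabla F^I$. By construction $(S^I)^\perp=O(\varepsilon^4)$. The field $U$ solves (1.2) up to $O(\varepsilon^{2-})$, and $\operatorname{div}m=0$ exactly. By parity and (4.2), the mass, momentum and energy moments of $S^I$ are $0$, $O(\varepsilon^{5-})$ and $O(\varepsilon^{4-})$. Thus $\|(S^I,0)\|_{\mathcal Y}\lesssim\varepsilon^{3-}$.

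*Layer residual.* Since $G^\delta$ solves its equation exactly,
$$S^B:=S_a-S^I=\varepsilon^2\big(-\mathsf D\mathcal G+2Q(F_1+\varepsilon F_2+\varepsilon^2F_3,\mathcal G)+Q(\mathcal G,\mathcal G)\big).$$
By (3.6), $\|\langle\eta\rangle^2S^B\|_-\lesssim\varepsilon^{\frac52-}$ and $\|S^B/\langle v\rangle\|_\infty\lesssim\varepsilon^{3/4}$. Hardy's inequality bounds the $H^{-1}$ term of $Y$ by $C\|\eta S^B\|_-$. Only the contribution to $\ell$ remains.

Let $x_b$ be the boundary point nearest to $x$. In $\Psi/\varepsilon$, replace $\psi$ by $-d\,\omega(x_b)$, and replace $q,\zeta,\nabla\psi,\omega$ by their values at $x_b$. This gives
$$\Psi^0=q(x_b)+\omega(x_b)\cdot\big((\alpha(T(x_b))-T\eta)v+Bn+\chi H^\delta\big).$$
Hardy's inequalities of orders one and two give $\|\langle\eta\rangle^{-2}(\Psi/\varepsilon-\Psi^0)\|_*\lesssim\varepsilon$ in the collar. The replacement therefore changes $\ell$ by $O(\varepsilon^{\frac52-})$.

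Now write $\varepsilon^{-1}\iint S^B\Psi^0$ in the variables $(x_b,\eta,\xi)$. The Jacobian supplies a factor $\varepsilon$. The terms with $F_2,F_3$ are $O(\varepsilon^{3})$. Each other term is $\varepsilon^2$ times the integral of a product of three factors:

- $q(x_b)$ or a component of $\omega(x_b)$;
- a smooth function of $x$ and finitely many derivatives of $(T,m)$;
- a function of $(\eta,\xi)$ that depends only on $\delta$, whose $L^1(\langle\eta\rangle\,d\eta\,d\xi)$ norm is $O(\varepsilon^{0-})$ by Lemma 6.

Freezing the second factor at $x=x_b$, $U=U_0$ costs $O(\varepsilon^{3-})$. Hence
$$\varepsilon^{-2}\iint S^B\Psi=\varepsilon^2\int_{\partial\Omega}(a_0q+a_1\cdot\omega)+O(\varepsilon^{\frac52-}).\tag{4.3}$$
The functions $a_0,a_1$ are $O(\varepsilon^{0-})$ in every $C^k$ and **do not depend on $U_1$**. They are independent of the local frame, hence $\mathbb G$-invariant.

*Boundary residual.* On $\gamma_-$ the definition of $G$ gives
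$$F_a=\mu-\varepsilon(\alpha_0\mu+\alpha_1e)\partial_nT+\varepsilon\mu\,v\cdot\big(m-\tfrac\beta T\nabla_\tau T\big)+\varepsilon^2F_2+\varepsilon^3F_3+\varepsilon(G^\delta-G)\cdot\nabla T.$$
By (1.3) and the choice of $T_1$, the expansion of the first three terms up to order $\varepsilon$ is
$$\mu_{T_w}\big(1-\varepsilon\alpha_0\partial_nT_0+\varepsilon v\cdot u_w/T_w\big).$$
This is a multiple of $M_w$ up to $O(\varepsilon^2)$. So $F_a|_{\gamma_-}$ is a multiple of $M_w$ plus
$$g=\varepsilon^2\big(\mu\,v\cdot m_1+h_2+\text{a radial function}\big)+O(\varepsilon^{\frac94-}).$$
The error is measured in $|\cdot|_\gamma$ and comes from (3.2). The function $h_2$ is smooth and is determined by $U_0$ and the wall data. Indeed, $T_1|_{\partial\Omega}$ is already fixed, and $\partial_nT_1$ and $p$ enter only the radial term.

The total mass flux is exactly $\int F_a\,v\cdot n\,dv=\varepsilon^2m_1\cdot n$. Therefore
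$$h_a=-g+M_w\Big(\int_{v\cdot n<0}g|v\cdot n|\,dv+\varepsilon^2m_1\cdot n\Big).$$
It follows that $|h_a|_\gamma\lesssim\varepsilon^{2-}$, $\|h_a\|_\infty\lesssim\varepsilon$ and $\int_{v\cdot n<0}h_a|v\cdot n|=\varepsilon^2m_1\cdot n$.

By oddness in $v_\tau$, the function $\Xi^\delta$ annihilates radial functions, and
$$\int_{v\cdot n<0}M_w\,\Xi^\delta|v\cdot n|\,dv=O(\varepsilon).\tag{4.4}$$
Using (3.5) and (4.3), the full functional is
$$\ell(\psi,q)=\varepsilon^2\int_{\partial\Omega}\big[q\,(m_1\cdot n+a_0)+\omega\cdot(\Lambda(T_w)m_1+a_2)\big]+O(\varepsilon^{\frac94-}),$$
where $a_2$ has the same properties as $a_1$.

Choose $m_{1,\tau}=-a_{2,\tau}/\Lambda(T_w)$ and $m_1\cdot n=\bar a_0-a_0$, where $\bar a_0$ is the mean of $a_0$ over $\partial\Omega$. The integral then vanishes, because $\int_{\partial\Omega}q=0$. ∎

## 5. The linear problem

**Proposition 8.** *Suppose $\|(S,h)\|_{\mathcal Y}<\infty$ and $\iint S+\varepsilon\int_{\gamma_-}h|v\cdot n|=0$. Then*
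$$\varepsilon v\cdot\nabla f+Lf-2Q(F_a-\mu,f)=S,\qquad\mathcal Bf=h,\qquad\iint|v|^2f=0\tag{5.1}$$
*has a unique solution with $\|f\|_\infty<\infty$, and $\|f\|_{\mathcal X}\lesssim\|(S,h)\|_{\mathcal Y}$.*

To define $\|f\|_{\mathcal X}$, let $\tilde c\in H^2\cap H^1_0$ solve $\tilde c-\varepsilon^2\Delta\tilde c=c$. Put
$$r=f-\tilde ce,\qquad[f]=\|r\|+\varepsilon\|\nabla\tilde c\|,\qquad\|f\|_{\mathcal X}=[f]+\varepsilon^{3/2}\|f\|_\infty.$$
The inequalities of Poincaré and Hardy, and the equation for $\tilde c$, give
$$\varepsilon\|f\|+\|\langle\eta\rangle^{-1}f\|+\|b\|\lesssim[f]\lesssim\|f\|.\tag{5.2}$$

Steps 1–4 prove $[f]\lesssim Y$ for every solution with $\|f\|_\infty<\infty$. Such solutions have bounded traces and satisfy Green's formula.

### Step 1. Trace and energy

On $\gamma$ write $f=z(x)\mu+f^\flat$ with $j(f^\flat)=0$. On $\gamma_-$,
$$f^\flat=h+z\big((2\pi T)^{-1/2}M_w-\mu\big).$$
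The bracket has zero incoming flux, and it is $O(\varepsilon)$ by (2.1).

Multiply (5.1) by $W^2f\,(v\cdot n)\langle v\rangle^{-1}(1-d/\varepsilon)_+$. By (2.2) and Lemma 5(a),
$$\varepsilon\int_\gamma W^2f^2(v\cdot n)^2\langle v\rangle^{-1}\lesssim\|\mathbf 1_{d<\varepsilon}f\|^2+\|S\|_-^2.$$
Restricting to $\gamma_-$ gives
$$\varepsilon^{1/2}\|z\|_{L^2(\partial\Omega)}\lesssim[f]+Y.\tag{5.3}$$

Next multiply (5.1) by $W^2f$. The boundary term is $\varepsilon/2$ times
$$|f^\flat|_{\gamma_+}^2-|f^\flat|_{\gamma_-}^2+2\int_\gamma z\varpi^2f^\flat\,v\cdot n.$$
Since $\int f^\flat v\cdot n\,dv=-\int_{v\cdot n<0}h|v\cdot n|\,dv$, the last integral is at most $C\|z\|_{L^2(\partial\Omega)}(|h|_\gamma+\varepsilon|f^\flat|_\gamma)$ in absolute value.

In the term where the derivative falls on $W$, the square of $\mathfrak p\mu+ce$ drops out by oddness. Hence
$$\varepsilon\Big|\iint W^2f^2\,v\cdot\nabla\log W\Big|\lesssim\varepsilon\|f\|\big(\|b\|+\|f^\perp\|\big)+\varepsilon^{1/2}\|f^\perp\|^2.$$
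By Lemma 5(c), the term with $Q(F_a-\mu,f)$ is at most $C\varepsilon\|f\|(\|f^\perp\|+\varepsilon\|f\|)$.

Finally, $|\iint W^2fS|\lesssim Y[f]$. For the part $r$ this is Cauchy–Schwarz. For the part $\tilde ce$, replace $\varpi$ by $1$ and use the $H^{-1}$ norm of the moments of $S$.

Put $D^2=\|f^\perp\|^2+\varepsilon|f^\flat|_\gamma^2$. Lemma 5(d), (5.2) and (5.3) now give
$$D^2\lesssim(\varepsilon\|f\|+Y)[f]+Y^2.\tag{5.4}$$

### Step 2. Macroscopic estimates

Let $E=D+\varepsilon\|f\|+Y$. We claim
$$\|\mathfrak p\|+\|c-\tilde c\|+\varepsilon\|\nabla\tilde c\|+\|\langle\eta\rangle^{-1}f\|\lesssim E.\tag{5.5}$$

The momentum equation reads $\nabla\mathfrak p=-\operatorname{div}\int v\otimes v\,f^\perp+\varepsilon^{-1}\int vS$. Since $\int\mathfrak p=0$, Nečas' inequality $\|\mathfrak p\|\lesssim\|\nabla\mathfrak p\|_{H^{-1}}$ bounds $\mathfrak p$.

Test (5.1) with $Z\cdot v\,(|v|^2-5T)$, where $Z\in H^1$ is a vector field with no boundary condition. The boundary contribution of $z\mu$ vanishes. Using $\varepsilon^{1/2}\|Z\|_{L^2(\partial\Omega)}\lesssim\|Z\|+\varepsilon\|\nabla Z\|$, we get
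$$\varepsilon\Big|\int c\operatorname{div}Z\Big|\lesssim E\,(\|Z\|+\varepsilon\|\nabla Z\|).$$
Take $Z=\nabla\tilde c$. Since $-\int c\Delta\tilde c=\|\nabla\tilde c\|^2+\varepsilon^2\|\Delta\tilde c\|^2$, this bounds $\varepsilon\|\nabla\tilde c\|$ and $\|c-\tilde c\|$.

Testing with $T^{-1}Z:v\otimes v$, for a symmetric matrix field $Z$, gives in the same way
$$\varepsilon\Big|\int b\cdot(2\operatorname{div}Z+\nabla\operatorname{tr}Z)\Big|\lesssim E\,(\|Z\|+\varepsilon\|\nabla Z\|).$$
Let $\tilde b\in H^2\cap H^1_0$ solve $\tilde b-\varepsilon^2(\Delta+2\nabla\operatorname{div})\tilde b=b$, and take $Z=\operatorname{sym}\nabla\tilde b$. Then $\|b-\tilde b\|+\varepsilon\|\nabla\tilde b\|\lesssim E$. Hardy's inequality for $\tilde b$ and $\tilde c$ completes (5.5).

### Step 3. A Gårding inequality

Define
$$\mathfrak a(f;\psi,q)=\iint\big[f\,v\cdot\nabla(q+\nabla\psi:B)+2Q(F_1,f)\,\nabla\psi:B\big].$$
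Test (5.1) with $\varepsilon^{-2}\Psi$. The interior terms of order $\varepsilon^{-1}$ cancel, by the equations for $B$ and $H^\delta$ and by $\operatorname{div}\psi=0$. We obtain
$$\mathfrak a(f;\psi,q)+2\varepsilon\iint Q(F_2,f)\,\nabla\psi:B+\iint f\,\nabla\zeta:v\otimes v=-\ell(\psi,q)-\mathcal E,\tag{5.6}$$
where
$$\begin{aligned}\mathcal E={}&\iint f\,\mathsf D\mathcal H+\frac2\varepsilon\iint Q(F_a-\mu,f)\mathcal H+2\iint Q(\mathcal G+\varepsilon^2F_3,f)\,\nabla\psi:B\\&-\int_{\gamma_+}f\,\omega\cdot\Xi^\delta\,v\cdot n+\int_{\gamma_-}j(f)M_w\,\omega\cdot\Xi^\delta|v\cdot n|.\end{aligned}$$

The interior terms of $\mathcal E$ are bounded by (3.6), (3.7) and (5.5). In the $\gamma_+$ term, $f$ may be replaced by $f^\flat$ by oddness, and $\Xi^\delta=H^\delta-H$ there. By (3.2) this term is $O(\delta^{1-}\varepsilon^{-1/2}D)\|\psi\|_{H^2}$. The $\gamma_-$ term is bounded by (4.4) and (5.3). Altogether,
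$$|\mathcal E|\lesssim E\,\|e^{-c_0\eta}\nabla^2\psi\|+\varepsilon^{1/3}([f]+E)\|\psi\|_{H^2}.\tag{5.7}$$

The form $\mathfrak a$ vanishes when $f$ is even in $v$. Moreover
$$\mathfrak a(\mu\,b\cdot v;\psi,q)=\int b\cdot\big(\nabla q+2\operatorname{div}(\Lambda\operatorname{sym}\nabla\psi)+\mathcal C\nabla\psi\big),\tag{5.8}$$
where $\mathcal C$ is a tensor bounded in every $C^k$. Since $\operatorname{div}\zeta=0$, the third term of (5.6) vanishes on odd functions and on radial functions. In particular it involves only $f^\perp$.

Choose the admissible pair solving $\nabla q+2\operatorname{div}(\Lambda\operatorname{sym}\nabla\psi)=b$. Write $\|b\|_{-1}$ for the norm in $(H^1)^*$. Then (5.6)–(5.8) give
$$\|b\|\lesssim\|b\|_{-1}+E+\varepsilon^{1/3}[f].$$
With (5.5), this yields $[f]\lesssim\|b\|_{-1}+E$. Insert (5.4), apply Young's inequality, and use $\|f\|\lesssim\|\tilde c\|+[f]$. The result is
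$$[f]\lesssim\varepsilon\|\tilde c\|+\|b\|_{-1}+Y.\tag{5.9}$$
No smallness of $U_0$ has been used.

### Step 4. Removing the compact terms

Suppose $[f]\lesssim Y$ fails. Then along a sequence $\varepsilon\to0$ there are solutions with $[f]=\varepsilon$ and $Y=o(\varepsilon)$. By (5.2) and (5.4), $E\lesssim\varepsilon$. Along a subsequence,
$$\tilde c\rightharpoonup\theta\ \text{ in }H^1_0,\qquad r/\varepsilon\rightharpoonup f_1\ \text{ in }L^2(\langle v\rangle W_*^2),\qquad b/\varepsilon\rightharpoonup m':=\int vf_1\ \text{ in }L^2.$$
Also $f\to\theta e$ strongly in $L^2(\langle v\rangle W_*^2)$. By (5.9) and Rellich's theorem, $(\theta,m')\ne0$.

In the rest of this step, coefficients are evaluated at $U_0$, and $F_j'$, $\Sigma'$ denote linearizations in the direction $(\theta,m')$.

*Identification of $f_1$.* Divide (5.1) by $\varepsilon$ and pass to the limit:
$$v\cdot\nabla(\theta e)+Lf_1-2Q(F_1,\theta e)=0.$$
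Linearizing the first identity in (4.1) shows that $F_1'$ satisfies the same equation. Testing against $\mu^{-1}L^{-1}\phi$, for $\phi$ in the rescaled class $\mathcal S$ with zero moments, gives $(f_1-F_1')^\perp=0$. Both functions have momentum $m'$. So $f_1-F_1'$ is radial.

*The limit equations.* Divide (5.6) by $\varepsilon$, with $(\psi,q)$ fixed and smooth. By (5.7), $\mathcal E/\varepsilon\to0$. In the first and third terms $f$ may be replaced by $r$. The third term then tends to zero, because $f_1$ is odd plus radial and $\zeta$ converges in $H^1$. Thus
$$\mathfrak a(F_1';\psi,q)+2\iint Q(F_2,\theta e)\,\nabla\psi:B=0.\tag{5.10}$$
The constant added to $p$ plays no role here, since $Q(\mu,e)=0$.

Taking $\psi=0$ gives $\operatorname{div}m'=0$. The energy moment of (5.1), divided by $\varepsilon^2$, gives $\operatorname{div}\int|v|^2vF_1'=0$. By (4.2) this is the linearized heat equation
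$$\Delta(\kappa\theta)=\tfrac52(m'\cdot\nabla T_0+m_0\cdot\nabla\theta).$$
In particular $\theta\in H^2$.

*The boundary condition for $m'$.* The function $F_1'-\mu\,m'\cdot v$ is now $H^1$ in $x$ and has zero momentum. Its boundary value $-A\cdot n\,\partial_n\theta$ is even in $v_\tau$, whereas $\nabla\psi:B=\omega\cdot Bn$ is odd in $v_\tau$. So this part of (5.10) can be integrated by parts with no boundary term. By (5.8),
$$\int m'\cdot\big(\nabla q+2\operatorname{div}(\Lambda\operatorname{sym}\nabla\psi)\big)=\int\mathbb F:\nabla\psi$$
for some $\mathbb F\in L^2$.

Lax–Milgram gives a divergence-free $m''\in H^1_0$ satisfying the same identity. The expression in parentheses ranges over all smooth vector fields, so $m'=m''\in H^1_0$.

*Conclusion.* We may now integrate all of (5.10) by parts:
$$\int_\Omega\nabla\psi:\int B\,\big(-v\cdot\nabla F_1'+2Q(F_1,F_1')+2Q(F_2,\theta e)\big)\,dv=0.$$
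Linearize the second statement of (4.1). Since $B$ annihilates radial functions, the inner integral equals $\int B\,LF_2'=\Sigma'$. Hence $\nabla p'+\operatorname{div}\Sigma'=0$ for some $p'$.

By elliptic regularity, $(\theta,m',p')$ is a smooth invariant solution of the linearized system, with $\theta=m'=0$ on $\partial\Omega$. This contradicts nondegeneracy. Therefore $[f]\lesssim Y$.

### Step 5. The $L^\infty$ estimate

For $t\in[0,1]$ put
$$\mathcal A_tf=\big(\varepsilon v\cdot\nabla f+\nu f-tKf-2tQ(F_a-\mu,f),\ \ f|_{\gamma_-}-tM_wj(f)\big).$$
We claim that there are finitely many $\phi_i\in C_c^\infty(\mathbb R^3)$, independent of $\varepsilon$ and $t$, such that $\mathcal A_tf=(S,h)$ implies
$$\|f\|_\infty\lesssim\|S/\langle v\rangle\|_\infty+\|h\|_\infty+\Theta(f),\tag{5.11}$$
where
$$\Theta(f)=\sup_x\ \varepsilon^{-3}\int_{y\in\Omega,\,|y-x|<\varepsilon}\mathfrak m(y)\,dy,\qquad\mathfrak m=\max_i\Big|\int\phi_i\,wf\,dv\Big|.$$

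Let $\mathcal F$ be the family of all functions $\mathsf k(x,v,\cdot)$ and $(v\cdot n)_+/w(x,\cdot)$. Given $\sigma>0$, there are finitely many $\phi_i$ such that, for small $\varepsilon$, each member of $\mathcal F$ is within $\sigma$ of some $\phi_i$ in $L^1$. Indeed, large velocities are negligible by the proof of Lemma 5(b). For bounded velocities, the members of $\mathcal F$ depend continuously in $L^1$ on the bounded parameters $T,v,n$.

Let $g=wf$, $J=\sup|j(f)|$ and $\mathfrak d=\|S/\langle v\rangle\|_\infty+\|h\|_\infty+\sigma\|f\|_\infty$, and take $\varepsilon<\sigma$. By (2.2), the damping in the equation for $g$ is at least $\nu_0\langle v\rangle$ for some $\nu_0>0$. Let $t_b$ be the exit time of $s\mapsto x-\varepsilon sv$. Then
$$|g(x,v)|\le CJe^{-\nu_0t_b}+C\mathfrak d+\int_0^{t_b}e^{-\nu_0s}\,\mathfrak m(x-\varepsilon sv)\,ds.$$

Integrate against $|\phi|$ with $\phi\in\mathcal F$. In the last term, replace $\phi$ by a nearby $\phi_i$ and discard very small and very large $s$. This costs $C\sigma\|f\|_\infty$. Changing variables to $y=x-\varepsilon sv$ gives
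$$\int|\phi g|\,dv\le CJ\int|\phi|e^{-\nu_0t_b}\,dv+C\mathfrak d+C_\sigma\Theta(f).$$

On $\gamma_+$ the interior ball condition gives $t_b\gtrsim v\cdot n/(\varepsilon|v|^2)$. So for $\phi=(v\cdot n)_+/w$ the coefficient of $J$ tends to zero, and $J\le C\mathfrak d+C_\sigma\Theta(f)$. (A related one-reflection argument appears in [CZ].)

Taking $\phi=\mathsf k(x,v,\cdot)$ now bounds $\|Kf\|_\infty$ by the same quantity. One more integration along characteristics bounds $\|f\|_\infty$ by it as well. Fixing $\sigma$ small proves (5.11).

By the inequalities of Hölder and Sobolev,
$$\Theta(f)\lesssim\varepsilon^{-3/2}\|r\|+\varepsilon^{-1/2}\|\tilde c\|_{L^6}\lesssim\varepsilon^{-3/2}[f].$$
Together with Step 4, this gives the estimate in Proposition 8.

### Step 6. Solvability

Fix $\varepsilon$. Regard $\mathcal A_t$ as a map between the Banach spaces with norms
$$\|f\|_\infty+\|v\cdot\nabla f/\langle v\rangle\|_\infty\qquad\text{and}\qquad\|S/\langle v\rangle\|_\infty+\|h\|_\infty.$$
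By velocity averaging [GLPS], if $g$ and $v\cdot\nabla g$ are bounded in $L^2_{\rm loc}$, then $\int\phi_ig\,dv$ is precompact in $L^2_{\rm loc}$. Our averages are also uniformly bounded, so $\Theta$ is a compact seminorm.

By (5.11), every $\mathcal A_t$ is therefore semi-Fredholm. The operator $\mathcal A_0$ is invertible by integration along characteristics. Hence $\mathcal A_1$ has index zero.

By Steps 1–4, $\mathcal A_1$ is injective on the hyperplane $\iint|v|^2f=0$. By conservation of mass, its range lies in the hyperplane $\iint S+\varepsilon\int_{\gamma_-}h|v\cdot n|=0$. Index zero forces it to be a bijection between these hyperplanes. ∎

## 6. Proof of Theorem 1

**The nonlinear estimate.** We claim
$$\|(Q(f,g),0)\|_{\mathcal Y}\lesssim\varepsilon^{-2}\|f\|_{\mathcal X}\|g\|_{\mathcal X}.\tag{6.1}$$
The maximum principle gives $\sup|\tilde c|\lesssim\|f\|_\infty$. By interpolation and Sobolev's inequality, $\tilde c$, $|r|_+$ and $|f|_+$ are all $O(\varepsilon^{-1}\|f\|_{\mathcal X})$ in $L^4_x$. Since $Q$ has zero moments, Lemma 5(a) bounds every term in (6.1) except
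$$\ell=\varepsilon^{-1}\iint Q(f,g)\,(\nabla\psi:B+\mathcal H).$$
Write
$$Q(f,g)=\tilde c_f\tilde c_g\,Q(e,e)+Q(r_f,g)+Q(\tilde c_fe,r_g).$$
The first term is radial, so both $B$ and $\mathcal H$ annihilate it. The other two are bounded by Hölder's inequality in $L^2\times L^4\times L^4$, using $\|\nabla\psi\|_{L^4}\lesssim\|\psi\|_{H^2}$. This proves (6.1).

**Existence and local uniqueness.** The function $F=F_a+f$ solves (1.1) with the required normalization exactly when $f$ solves (5.1) with data $(S_a+Q(f,f),h_a)$. These data satisfy the compatibility condition by conservation of mass.

By Propositions 7 and 8 and (6.1), the solution map is a contraction of the ball $\|f\|_{\mathcal X}\le c_0\varepsilon^2$, for a small fixed $c_0$. So this ball contains exactly one normalized invariant solution, and
$$\|f\|_{\mathcal X}\lesssim\varepsilon^{\frac94-}.$$

Hence $\|F-\mu\|_\infty\lesssim\varepsilon^{\frac34-}$, which gives the pointwise estimate. The odd moments of $f$ involve only $r$, and $\|\mathcal G\|\lesssim\varepsilon^{1/2}$. The flux estimates therefore follow from (4.2) and (2.1).

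**Positivity.** The pointwise estimate gives $F>0$ for $|v|\le N_\varepsilon$, where $N_\varepsilon\to\infty$. It also gives $j(F)>0$, so the negative part $F_-$ vanishes on $\gamma_-$.

Let $Q^+$ be the symmetric gain term and $\nu_F\gtrsim\langle v\rangle$ the collision frequency of $F$. Since $Q^+(F,F)\ge-2Q^+(F_+,F_-)$,
$$\varepsilon v\cdot\nabla F_-+\nu_FF_-\le2\cdot\mathbf 1_{|v|>N_\varepsilon}\,Q^+\big(\mu+|F-\mu|,F_-\big).$$
Multiply by $w$ and integrate along characteristics. Lemma 5(a),(b) gives
$$\|F_-\|_\infty\lesssim(N_\varepsilon^{-1}+\varepsilon^{2/3})\|F_-\|_\infty.$$
Thus $F_-=0$. ∎

## 7. Proofs of the corollaries

**Corollary 2.** Periodize the unbounded directions, and let $\mathbb G$ be the group of isometries preserving each wall. Invariant vector fields are normal to the walls and depend only on the normal coordinate, so they are gradients.

Let $T_0^{3/2}$ be harmonic with the given wall values, and let $m_0=0$. Then $\operatorname{div}\Sigma$ is invariant, hence a gradient, and (1.2)–(1.3) hold.

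An invariant divergence-free $m'$ that vanishes on the walls is zero. The linearized heat equation then reads $\Delta(\kappa\theta)=0$, so $\theta=0$. The solution is nondegenerate. ∎

**Corollary 3.** Put $\bar T=\vartheta(x_1/N)$. Then $\|\nabla\bar T\|_{H^k}\lesssim N^{-1/2}$ for every $k$. A stream function extends the boundary value of $m$ to a divergence-free field $\bar m$ with $\|\bar m\|_{H^3}\lesssim N^{-1/2}$.

Write $T=\bar T+\theta$ and $m=\bar m+m'$, where $(\theta,m')\in H^4\times H^3$ vanishes on the walls and $\operatorname{div}m'=0$. System (1.2) becomes
$$\Delta(\kappa(\bar T)\theta)=\mathcal N_1,\qquad\nabla p-\operatorname{div}\big(2\Lambda(\bar T)\operatorname{sym}\nabla m'-k_1(\bar T)(\nabla^2\theta)^\circ\big)=\operatorname{div}\mathcal N_2.$$

This triangular linear system has a solution operator $H^2\times H^2\to H^4\times H^3$ bounded uniformly in $N$. The energy estimates use only Poincaré's inequality in $x_3$, and the higher estimates follow by summing local elliptic estimates over unit cells.

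The space $H^2$ is an algebra, uniformly in $N$. So on a ball of small radius $\rho$, the map $(\mathcal N_1,\mathcal N_2)$ has norm $O(N^{-1/2}+\rho^2)$ and Lipschitz constant $O(N^{-1/2}+\rho)$.

For large $N$ the contraction principle gives a solution, which is smooth by elliptic regularity. Its linearization is a small perturbation of an isomorphism, so it is nondegenerate. ∎

**Corollary 4.** For $T_0=1$, system (1.2) is the Navier–Stokes system. The linearized heat equation $\kappa\Delta\theta=\frac52u\cdot\nabla\theta$ forces $\theta=0$. So it suffices to find a Navier–Stokes solution with invertible linearization. We use a parity argument from analytic bifurcation theory (cf. [BT]).

The boundary data are tangential, so Leray's a priori estimate applies [Ga]. Hence the set of solutions $(u,s)$ with $s$ in a compact interval is compact in $H^1\times\mathbb R$.

Near any solution, Lyapunov–Schmidt reduction gives an analytic equation $\Phi(y,s)=0$, with $\Phi:\mathbb R^k\times\mathbb R\to\mathbb R^k$. Nondegeneracy means $\det\partial_y\Phi\ne0$.

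Consider the irreducible components of the complex germ $\{\Phi=0\}$ on which this determinant is not identically zero. There are finitely many, and they are curves by the implicit function theorem. On them the determinant can vanish only at the base point. Each has either zero or two real half-branches [Mi, §3], and $s$ is strictly monotone along each half-branch.

Over a bounded range of $s$, the closure of the set of nondegenerate solutions is therefore a finite graph. Its vertices have even degree, and its edges project injectively to the $s$-axis. So the number of nondegenerate solutions has the same parity for all $s$ outside the discrete set of vertex values.

For small $s$ the solution is unique and nondegenerate. The number is therefore odd, and in particular not zero. ∎
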